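\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\detlb}{detlb}
\DeclareMathOperator{\maxdet}{maxdet}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\KL}{KL}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\eps}{\varepsilon}

\title{Optimal Inapproximability of the Determinant Lower Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The determinant lower bound $\detlb(A)$ of Lov\'asz, Spencer and Vesztergombi is the maximum of $|\det B|^{1/k}$ over all $k$ and all $k\times k$ submatrices $B$ of $A$. For $N\times N$ matrices it can be approximated within a factor $O(\log N)$ by computing the $\gamma_2$ norm. Nikolov asked whether a constant factor is possible, and this question motivated the work of Anari and Vuong on subdeterminant maximization.

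We show that the logarithmic factor is optimal. There is a constant $c>0$ such that, unless NP has quasi-polynomial time algorithms, $\detlb$ cannot be efficiently approximated within $c\log N$, even for matrices with entries in $\{0,1\}$. The main tool is a multi-prover game whose soundness is measured in entropy. On an unsatisfiable formula, provers who signal very little to each other must give answers whose entropy is a constant fraction of the logarithm of the size of the game.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns the complexity of finding a large subdeterminant when the order of the submatrix is not prescribed. For a real matrix $A$, let $\maxdet_k(A)$ be the largest absolute value of a $k\times k$ minor, and put
\[
\detlb(A):=\max_{k\ge 1}\ \maxdet_k(A)^{1/k}.
\]
Lov\'asz, Spencer and Vesztergombi \cite{LSV86} proved that the hereditary discrepancy of $A$ is at least $\detlb(A)/2$. Matou\v{s}ek \cite{Mat13} proved a converse up to a polylogarithmic factor. For $m\times n$ matrices, Jiang and Reis \cite{JR22} reduced that factor to $O(\sqrt{\log m\log n})$, and Li and Nikolov \cite{LN23} showed that this is tight for nearly the whole range of $m$. See \cite{BN26} for a recent account.

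The best known algorithm for $\detlb$ is due to Matou\v{s}ek, Nikolov and Talwar \cite{MNT20}. They showed that the factorization norm $\gamma_2$, which is computable by semidefinite programming, satisfies
\begin{equation}\label{eq:gamma2}
\detlb(A)\le\gamma_2(A)\le O(\log N)\cdot\detlb(A)
\end{equation}
for $N\times N$ matrices. Nikolov \cite{Nik15} approximated $\maxdet_k^{1/k}$ within a constant factor for matrices with exactly $k$ rows, and asked for a constant factor approximation of $\detlb$. With that goal in mind, Anari and Vuong \cite{AV20} approximated $\maxdet_k^{1/k}$ within $k^{O(1)}$ for all matrices. This does not improve on \eqref{eq:gamma2} when the best $k$ is large.

The known hardness results are far from these ratios. For a prescribed $k$, it is NP-hard to approximate $\maxdet_k^{1/k}$ within some constant greater than $1$ \cite{CMI13,DEFM15}. Hereditary discrepancy is NP-hard to approximate within any factor below $2$ \cite{AGH17}. We know of no published superconstant hardness for $\detlb$.

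We determine the approximability of $\detlb$ up to a constant factor.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Unless $\mathrm{NP}\subseteq\mathrm{DTIME}\big(2^{(\log n)^{O(1)}}\big)$, no polynomial or quasi-polynomial time algorithm approximates $\detlb(A)$ within a factor $c\log N$ for all $A\in\{0,1\}^{N\times N}$.
\end{theorem}

Under this assumption, which is the one used by Lund and Yannakakis for set cover \cite{LY94}, the threshold is therefore $\Theta(\log N)$, both for general matrices and for set systems. In particular, Nikolov's question has a negative answer.

It was known that the analysis of $\gamma_2$ cannot be improved. The $N\times N$ triangular matrix
\[
\begin{bmatrix}1&0&\cdots&0\\ 1&1&\cdots&0\\ \vdots&\vdots&\ddots&\vdots\\ 1&1&\cdots&1\end{bmatrix}
\]
has $\detlb=1$ and $\gamma_2=\Theta(\log N)$ \cite{MNT20}. It is a sum of about $\log N$ dyadic pieces whose singular values lie at different scales. The norm $\gamma_2$ adds the contributions of all scales, while a determinant sees essentially one of them. The proof of Theorem~\ref{thm:main} shows that it is hard to decide whether such pieces can be brought to a common scale by passing to a submatrix.

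\subsection{Techniques}

We encode a multi-prover game as a matrix with $L=\Theta(\log N)$ pieces. A row specifies the random string of the verifier and the answers of all provers. A column specifies one prover, a question, and a guess for an $L$-bit hash of the answer. The $d$-th piece tests whether the first $d$ bits of the guess are correct. If the provers have consistent deterministic answers, there is a submatrix in which all tests succeed together. A pattern of Hadamard signs then makes the $L$ pieces add up.

In the other direction, any set of rows defines a randomized strategy for the provers. The proof treats two kinds of behavior separately. If an answer reveals much about the verifier's hidden randomness, the corresponding entries have low rank or are sparse. If the answers have high entropy, their hashes are equidistributed, and the pieces separate into different scales as in the triangular matrix. So we need a game in which, on an unsatisfiable formula, almost every prover behaves in one of these two ways.

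The entropy has to be \emph{linear} in the logarithm of the size of the game. To deduce this from ordinary soundness one would want polynomially small error, as in the sliding scale conjecture. We force the entropy directly instead. The provers open a Merkle tree \cite{Mer89} built over a PCP, as in Kilian's protocol \cite{Kil92}, with a fresh key at each level, as in the hash compositions of Naor and Yung \cite{NY89}. The hash function is a lossless expander of Guruswami, Umans and Vadhan \cite{GUV09}. We show that the tree binds even unbounded provers, as long as its root has low entropy. The resulting entropy inequality adds up under parallel repetition, by a chain rule argument in the tradition of Raz \cite{Raz98} and Holenstein \cite{Hol09}. Finally, we pass from two provers to many with an error-correcting code, following Feige \cite{Fei98}.

\section{Preliminaries}\label{sec:prelim}

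We write $[n]=\{1,\dots,n\}$, and all logarithms are to base $2$. The submatrix of $A$ with rows $I$ and columns $J$ is $A_{I,J}$. The singular values of $B$ are $\sigma_1(B)\ge\sigma_2(B)\ge\cdots$.

\begin{fact}\label{fact:sv}
Let $B$ and $E$ be $k\times k$ matrices, and let $0\le j\le k$.
\begin{enumerate}
\item[(a)] $\sigma_1(B)\cdots\sigma_j(B)\le 2^k\detlb(B)^j$.
\item[(b)] If $\rank(B-E)\le j$, then $\sigma_{j+i}(B)\le\sigma_i(E)$ for $1\le i\le k-j$.
\end{enumerate}
\end{fact}

Part (b) is Weyl's inequality. For (a), the Cauchy--Binet formula expresses the $j$-th elementary symmetric function of the $\sigma_i(B)^2$ as the sum of the squared $j\times j$ minors, of which there are at most $4^k$.

For each set whose size is a power of two, we identify the set with a vector space over $\F_2$ and write $\chi(x,x')=(-1)^{\langle x,x'\rangle}$. The matrix $\chi$ has orthogonal rows.

A family $G$ of maps $\{0,1\}^n\to\{0,1\}^L$ is \emph{pairwise independent} if $(g(b),g(b'))$ is uniform for a uniform $g\in G$ whenever $b\ne b'$. For $n\ge L$, the affine maps of $\F_{2^n}$, truncated to $L$ bits, form such a family with $4^n$ members, counted with multiplicity.

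We write $H$ for Shannon entropy and $\KL$ for relative entropy. We use Pinsker's inequality in the form $\|P-Q\|_1\le\sqrt{2\KL(P\|Q)}$. Two deeper results are used as black boxes.

\begin{theorem}[PCP theorem \cite{AS98,ALMSS98}]\label{thm:pcp}
For some constant $\gamma>0$, it is NP-hard to distinguish satisfiable 3-CNF formulas from those in which every assignment violates at least a $2\gamma$ fraction of the clauses.
\end{theorem}

\begin{theorem}[Lossless expanders \cite{GUV09}]\label{thm:guv}
Let $n,m,\kappa$ be positive integers, and let $R$ be an irreducible polynomial of degree $n$ over $\F_q$. Regard $\pi\in\F_q^n$ as a polynomial of degree less than $n$, and for $y\in\F_q$ put
\[
f_y(\pi):=\big((\pi^{\kappa^i}\bmod R)(y)\big)_{i=0}^{m-1}\in\F_q^m .
\]
Then every $S\subseteq\F_q^n$ with $|S|\le\kappa^m$ satisfies
\[
\big|\{(y,f_y(\pi)) : y\in\F_q,\ \pi\in S\}\big|\ \ge\ \big(q-(n-1)(\kappa-1)m\big)\,|S|.
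\]
\end{theorem}

\section{Hardness via Multi-Prover Games}\label{sec:reduction}

This section describes the reduction and derives Theorem~\ref{thm:main} from two statements that are proved later. We begin with the games we need.

\begin{definition}\label{def:game}
An \emph{$r$-prover game} consists of the following data:
\begin{itemize}
\item a finite set $U$ of \emph{seeds}, and for each $u\in U$ a finite nonempty set $\Sigma_u$ of \emph{responses};
\item for each prover $s\in[r]$, a \emph{question} map $u\mapsto w_s(u)$, where all fibers of all these maps have the same size $D$, a power of two;
\item for each prover $s\in[r]$, an \emph{answer} $b_s(u,a)$, defined for $u\in U$ and $a\in\Sigma_u$.
\end{itemize}
The \emph{view} of prover $s$ is $v_s(u,a):=(w_s(u),b_s(u,a))$. The game is \emph{consistent} if there are responses $a^*(u)\in\Sigma_u$ such that, for every $s$, the answer $b_s(u,a^*(u))$ depends only on $w_s(u)$.
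\end{definition}

\begin{definition}\label{def:sound}
A \emph{strategy} is an arbitrary probability distribution $P$ on pairs $(u,a)$ with $a\in\Sigma_u$. Fix a parameter $L$. Prover $s$ is \emph{quiet} at a pair $(u,a)$ in the support of $P$ if its view $v=v_s(u,a)$ satisfies
\[
P(v_s=v)\ge 8^{-L}\qquad\text{and}\qquad P(u\mid v_s=v)\le L^7/D .
\]
The game is \emph{$L$-sound} if, under every strategy, the expected number of quiet provers is at most $2$.
\end{definition}

Thus the view of a quiet prover is not too unlikely, and it says little more about the seed than the question does. The seed need not be uniform under a strategy. In a consistent game with $|U|\le 2^L$, a uniform seed with the response $a^*(u)$ makes all $r$ provers quiet. The following theorem is proved in Section~\ref{sec:game}.

\begin{theorem}\label{thm:game}
There is a deterministic algorithm that, given a 3-CNF formula of size $n$, outputs a power of two $L$ with $64\le L=O(\log^9 n)$, and a game with $r=L^4$ provers and $|U|\le 2^L$. Responses and answers are strings of $O(L)$ bits, and the running time is $2^{O(L)}$. The game is consistent if the formula is satisfiable, and $L$-sound otherwise.
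\end{theorem}

Fix a game with these parameters. Let $G$ be a pairwise independent family of maps from answers to $\{0,1\}^L$, whose size is a power of two and at most $2^{O(L)}$. Put
\[
M:=D|G|,\qquad \theta:=rM .
\]
We define a matrix $A$ with entries in $\{0,1\}$. Its rows and columns are the tuples
\[
\xi=(u,a;\ s',g',\alpha,\beta')\qquad\text{and}\qquad \eta=(u',z;\ s,g,\alpha',\beta),
\]
respectively, where $u,u'\in U$, $a\in\Sigma_u$, $z\in\{0,1\}^L$, and the last four coordinates range over $[r]\times G\times\Z_L\times\Z_L$. Let $d(\alpha,\beta)\in\{0,\dots,L-1\}$ be the residue of $\alpha+\beta$. We set $A_{\xi,\eta}=1$ exactly when
\begin{enumerate}
\item[(i)] $w_s(u)=w_s(u')$;
\item[(ii)] $g(b_s(u,a))$ and $z$ agree in their first $d(\alpha,\beta)$ bits;
\item[(iii)] the sign $\chi_s(u,u')\,\chi(s',s)\,\chi(g',g)\,\chi(\alpha,\alpha')\,\chi(\beta',\beta)$ equals $+1$.
\end{enumerate}
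Here $\chi_s$ is the matrix $\chi$ of the fiber of $w_s$ that contains $u$ and $u'$.

\begin{lemma}\label{lem:complete}
If the game is consistent, then $\detlb(A)\ge L\sqrt\theta/8$.
\end{lemma}

\begin{proof}
Keep the rows with $a=a^*(u)$ and the columns with $z=g(b_s(u',a^*(u')))$. They form a square submatrix $A^*$ of even order $k=|U|\,r\,|G|\,L^2$, in which (i) implies (ii). Let $B$ be the $k\times k$ matrix whose entry is the sign in (iii) where (i) holds, and zero elsewhere. Then $2A^*=B+|B|$, with absolute values taken entrywise.

Consider the inner product of two rows of $B$. The sum over $(g,\alpha',\beta)$ vanishes unless the rows agree in $(g',\alpha,\beta')$. For each fixed $s$, the sum over $u'$ vanishes unless they agree in $u$, in which case it equals $D$. The remaining sum over $s$ vanishes unless they agree in $s'$. So $BB^{\mathsf T}$ is $L^2\theta$ times the identity.

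A column of $|B|$ depends only on $(s,u')$, so $\rank|B|\le r|U|\le k/2$. Fact~\ref{fact:sv}(b) gives $\sigma_{k/2}(2A^*)\ge\sigma_k(B)=L\sqrt\theta$. By Fact~\ref{fact:sv}(a),
\[
(L\sqrt\theta/2)^{k/2}\le 2^k\detlb(A)^{k/2}.\qedhere
\]
\end{proof}

The matching statement for sound games is proved in Section~\ref{sec:sparse}.

\begin{lemma}\label{lem:sound}
If the game is $L$-sound, then $\detlb(A)\le 182\sqrt\theta$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given a formula of size $n$, build the game of Theorem~\ref{thm:game} and the matrix $A$, and pad $A$ with zeros to make it square. This takes time $2^{O(L)}$, and the order $N$ of the matrix satisfies $\log N\le C_0L$ for an absolute constant $C_0$. The bounds in Lemmas~\ref{lem:complete} and~\ref{lem:sound} differ by a factor $L/1456$. Hence, for $c<1/(1456\,C_0)$, an approximation within $c\log N$ decides satisfiability. Any running time that is quasi-polynomial in $N$ is quasi-polynomial in $n$.
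\end{proof}

\begin{remark}
The reduction is not polynomial, because Section~\ref{sec:game} repeats a game polylogarithmically many times. We leave open whether $\mathrm{P}\ne\mathrm{NP}$ alone implies the same threshold.
\end{remark}

\section{Low Rank, Sparsity and Small Subdeterminants}\label{sec:sparse}

We now prove Lemma~\ref{lem:sound}. The reason that all subdeterminants are small is that no square submatrix is rigid in the sense of Valiant \cite{Val77}.

\begin{theorem}[Decomposition]\label{thm:decomp}
Suppose that the game is $L$-sound. Then every $k\times k$ submatrix of $A$ is the sum of a matrix of rank at most $k/2$ and a $\{0,1\}$-matrix with at most $1026\,\theta k$ ones.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:sound} using Theorem~\ref{thm:decomp}]
Let $B$ be a $k\times k$ submatrix with $|\det B|=\detlb(A)^k$. Let $E$ be its sparse part, and put $j=\lfloor k/2\rfloor$. The squared singular values of $E$ sum to at most $1026\,\theta k\le 2052\,\theta(k-j)$. By Fact~\ref{fact:sv} and the inequality of arithmetic and geometric means,
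\[
\detlb(A)^k\le\prod_{i=1}^{j}\sigma_i(B)\prod_{i=1}^{k-j}\sigma_i(E)\le 2^k\detlb(A)^j\,(2052\,\theta)^{(k-j)/2}.
\]
Since $k-j\ge k/2$, this gives $\detlb(A)\le4\sqrt{2052\,\theta}\le182\sqrt\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
Fix $k$ rows $I$ and $k$ columns $J$. Let $P$ be the distribution of the pair $(u,a)$ of a uniformly random row of $I$. Let $n_s(v)$ be the number of rows of $I$ in which prover $s$ has view $v$, and let $n_s(u,v)$ be the number of these with seed $u$. Put
\[
\rho:=\max\{M,\ 8^{-L}k\}.
\]

\paragraph{Strips.} For $\xi\in I$ and $s\in[r]$, the \emph{strip} $(\xi,s)$ is the part of row $\xi$ that lies in the columns of $J$ with prover $s$. The $rk$ strips partition $A_{I,J}$. If $\xi$ has seed $u$ and gives view $v$ to prover $s$, we call the strip
\begin{itemize}
\item \emph{crowded}, if $n_s(u,v)>8r|G|L^2$;
\item \emph{common}, if it is not crowded and $n_s(v)>\rho$;
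\item \emph{rare}, if it is not crowded and $n_s(v)\le\rho$.
\end{itemize}

Crowded strips come from at most $k/(8|G|L^2)$ triples $(s,u,v)$. For a fixed triple, the entries of a strip are determined by $(g',\alpha,\beta')$ and the sign $\chi(s',s)$. So there are at most $2|G|L^2$ different strips per triple, and the crowded strips together form a matrix of rank at most $k/4$.

For a common strip we have $P(v_s=v)>8^{-L}$ and
\[
P(u\mid v_s=v)\le 8r|G|L^2/M=8L^6/D\le L^7/D .
\]
So prover $s$ is quiet. By $L$-soundness there are at most $2k$ common strips.

\paragraph{Cells.} A \emph{cell} is a tuple $\mu=(s,u',g,\alpha,\beta,p)$, where $p\in\{0,1\}^d$ and $d=d(\alpha,\beta)$. Let $J_\mu$ consist of the columns of $J$ that have these values of $s,u',g,\beta$ and whose string $z$ begins with $p$. Let $I_\mu$ consist of the rows $\xi\in I$ with this value of $\alpha$ such that $w_s(u)=w_s(u')$, the string $g(b_s(u,a))$ begins with $p$, and the strip $(\xi,s)$ is not crowded.

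The blocks $I_\mu\times J_\mu$ are disjoint. They cover exactly those positions outside the crowded strips where (i) and (ii) hold. Within a block, the factor $\chi(\alpha,\alpha')$ in (iii) depends only on the column, and the other factors depend only on the row. So each block of $A$ has rank at most $2$.

Each column lies in exactly $L$ of the sets $J_\mu$, one for each $\alpha$. Therefore
\begin{equation}\label{eq:cols}
\sum_\mu|J_\mu|=Lk .
\end{equation}
Call a cell \emph{wide} if $|J_\mu|>16L$. There are at most $k/16$ wide cells.

For a fixed triple $(s,u',g)$, let $\theta x_\alpha$ be the number of rare strips $(\xi,s)$ with question $w_s(u')$ and parameter $\alpha$. Let $y_\beta$ be the number of columns of $J$ with parameters $s,u',g,\beta$. We suppress the triple from the notation. Each strip is counted for at most $M$ triples, and $Mrk=\theta k$, so
\begin{equation}\label{eq:mass}
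\sum_{s,u',g}\sum_\alpha x_\alpha\le k,\qquad \sum_{s,u',g}\sum_\beta y_\beta=k .
\end{equation}
Write the number of rows $\xi\in I_\mu$ for which $(\xi,s)$ is rare as
\[
2^{-d}\theta x_\alpha+\Delta_\mu .
\]
The first term is the average of this number over $g\in G$. Define the \emph{load} of the cell to be $t_\mu:=2^{-d}x_\alpha|J_\mu|$. The next claim expresses the separation of scales: its bound does not grow with $L$.

\begin{claim}\label{clm:load}
For every $C>0$ we have $\sum_\mu\min\{t_\mu,C^2\}\le8Ck$.
\end{claim}

\begin{proof}
Put $\psi_d(x):=\min\{2^{-d}x^2,\,2^dC^2\}$. For $x>0$ this equals $Cx\,2^{-|d-\log(x/C)|}$, so $\sum_{d\ge0}\psi_d(x)\le4Cx$ for all $x\ge0$. With all coordinates of $\mu$ other than $p$ fixed,
\[
\sum_{p\in\{0,1\}^d}\min\{t_\mu,C^2\}\le\min\{2^{-d}x_\alpha y_\beta,\ 2^dC^2\}\le\psi_d(x_\alpha)+\psi_d(y_\beta).
\]
When one of $\alpha,\beta$ is fixed and the other varies, $d(\alpha,\beta)$ takes each value once. So the sum over $\alpha$ and $\beta$ is at most $4C(\sum_\alpha x_\alpha+\sum_\beta y_\beta)$. Now apply \eqref{eq:mass}.
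\end{proof}

Take $C=128$, and call a cell \emph{heavy} if $t_\mu>C^2$. By Claim~\ref{clm:load}, there are at most $k/16$ heavy cells, and the other cells have total load at most $1024k$.

The low-rank part of the decomposition consists of the crowded strips and the blocks of the wide or heavy cells. Its rank is at most $k/4+2(k/16+k/16)=k/2$. Let $\mathcal R$ be the set of remaining cells. It remains to count the positions in their blocks.

\begin{claim}\label{clm:dev}
We have $\sum_{\mu\in\mathcal R}|\Delta_\mu|\,|J_\mu|\le\theta k$.
\end{claim}

\begin{proof}
Fix $s,u',\alpha,\beta$. Among the $\theta x_\alpha$ rare strips counted above, let $\nu_b$ be the number with answer $b$. Then $\nu_b\le\rho$. By pairwise independence,
\[
\E_{g}\sum_p\Delta_\mu^2\le\sum_b\nu_b^2\le\rho\,\theta x_\alpha .
\]
Together with \eqref{eq:mass}, this gives $\sum_\mu\Delta_\mu^2\le L\rho\,\theta k$. We finish by the Cauchy--Schwarz inequality, in two cases.

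Suppose that $\rho=M=\theta/L^4$. No cell of $\mathcal R$ is wide, so \eqref{eq:cols} gives $\sum_{\mu\in\mathcal R}|J_\mu|^2\le16L^2k$. The product of the two sums of squares is at most $(16/L)\,\theta^2k^2$.

Suppose that $\rho=8^{-L}k$. There are at most $r|U||G|L^22^L\le\theta L^24^L$ cells, so $\sum_{\mu\in\mathcal R}|J_\mu|^2\le256\,\theta L^44^L$. The product is now at most $256\,L^52^{-L}\theta^2k^2$.

Both bounds are at most $\theta^2k^2$, since $L\ge64$.
\end{proof}

A common strip $(\xi,s)$ has $\xi\in I_\mu$ for exactly $ML$ cells with prover $s$, one for each choice of $(u',g,\beta)$. So the common strips contribute at most $2k\cdot ML\cdot16L\le\theta k$ positions to the blocks of $\mathcal R$. By Claim~\ref{clm:dev}, the rare strips contribute
\[
\sum_{\mu\in\mathcal R}\big(\theta t_\mu+\Delta_\mu|J_\mu|\big)\le1024\,\theta k+\theta k .
\]
The total is at most $1026\,\theta k$.
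\end{proof}

\section{Games with High-Entropy Answers}\label{sec:game}

It remains to prove Theorem~\ref{thm:game}. We first apply Theorem~\ref{thm:pcp} to the input formula. We then add unused variables and repeat the clauses cyclically, so that there are exactly $2^h$ variables and $2^h$ clauses, where $h=\Theta(\log n)$. We may assume that $h$ exceeds any fixed constant. If the input is unsatisfiable, every assignment now violates at least a $\gamma$ fraction of the clauses.

\subsection{Hashing and Decoding from a List}

Let $q$ be the least power of four with $\sqrt q\ge2h^6$, and set
\[
\eps:=h^{-2},\qquad m:=h^2,\qquad \Gamma:=\F_q^m,\qquad \ell:=\log|\Gamma|=\Theta(h^2\log h).
\]
Apply Theorem~\ref{thm:guv} with degree $2m$ and $\kappa=\sqrt q$. An irreducible polynomial can be found by exhaustive search in time $2^{O(\ell)}$. We obtain maps $f_y:\Gamma^2\to\Gamma$, indexed by \emph{keys} $y\in\F_q$. Call the $q$ pairs $(y,f_y(\pi))$ the \emph{neighbors} of $\pi\in\Gamma^2$. Every set $S$ with $|S|\le2^{\ell/2}$ has at least $q'|S|$ neighbors, where $q'$ is an integer with
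\[
q'\ge q-2m^2\sqrt q\ge(1-\eps)q .
\]

\begin{lemma}\label{lem:decode}
Let $\Lambda\subseteq\Gamma$ satisfy $|\Lambda|<\eps2^{\ell/2}$, and put
\[
\Pi:=\big\{\pi\in\Gamma^2:\ \Pr_y[f_y(\pi)\in\Lambda]\ge2\eps\big\}.
\]
Then $|\Pi|\le|\Lambda|/\eps$. Moreover, there is a map $\Dec:\F_q\times\Gamma\to\Gamma^2$ such that, for every $\pi\in\Pi$,
\[
\Pr_y\big[\Dec(y,f_y(\pi))=\pi\big]\ge1-\eps .
\]
\end{lemma}

\begin{proof}
Let $S\subseteq\Pi$ have size at most $2^{\ell/2}$. Counting its neighbors inside and outside $\F_q\times\Lambda$ gives
\[
(1-\eps)q|S|\le q|\Lambda|+(1-2\eps)q|S| .
\]
Hence $|S|\le|\Lambda|/\eps<2^{\ell/2}$. So $\Pi$ has no subset of size $2^{\ell/2}$, and we may take $S=\Pi$.

Every $S\subseteq\Pi$ therefore has at least $q'|S|$ neighbors. Hall's theorem, applied to $q'$ copies of each element, assigns $q'$ neighbors to each $\pi\in\Pi$ with no neighbor assigned twice. Let $\Dec$ send these neighbors to $\pi$, and define it arbitrarily elsewhere.
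\end{proof}

\subsection{A Two-Prover Game}

Take a complete binary tree whose leaves, at level $0$, are the variables, and whose root is at level $h$. Extend it above the root by a path with one node at each of the levels $h+1,\dots,2h$. For a clause $c$, let $V_i(c)$ be the set of ancestors at level $i$ of the variables of $c$. It has at most three nodes. For $i\ge h$ it is a single node that does not depend on $c$.

Nodes carry labels from $\Gamma$, and a leaf is read as true when its label is nonzero. Given keys $y_1,\dots,y_h$, labels are \emph{pushed up} as follows. A node at level $i\le h$ whose children have labels $\pi\in\Gamma^2$ receives $f_{y_i}(\pi)$. A node at level $i>h$ copies the label of its child.

Let $\Omega$ be the set of tuples $\omega=(c,y_1,\dots,y_h)$ consisting of a clause and $h$ keys. The game $\mathcal G_0$ is defined as follows.

\begin{description}
\item[Seeds.] A seed is $u=(i,j,\omega,\omega',\omega'')$, where $i\in[2h]$, $j\in\{i-1,i\}$ and $\omega,\omega',\omega''\in\Omega$. We call $(i,j)$ its \emph{type}. The letters $c$ and $y_1,\dots,y_h$ always refer to $\omega$.
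\item[Responses.] A response $a$ is a labeling of all children of the nodes of $V_i(c)$. If $i=1$, it must satisfy $c$.
\item[Questions.] The first prover receives $i$, and the second receives $j\bmod 2h$. Each also receives a copy of $\omega$ in which only the following coordinates are kept:
\[
\begin{array}{ll|ll}
\text{first prover}&&\text{second prover}&\\ \hline
i\le h:& c,y_1,\dots,y_{i-1}\quad&0<j<h:& c,y_1,\dots,y_j\\
i>h:& y_1,\dots,y_h& h\le j<2h:& y_1,\dots,y_h\\
&& j\in\{0,2h\}:&\text{none}
\end{array}
\]
The other coordinates are replaced by those of $\omega'$ for the first prover, and by those of $\omega''$ for the second.
\item[Answers.] The first answer is $b_1=a$. The second answer $b_2$ is empty if $j\in\{0,2h\}$. Otherwise it is a labeling of $V_j(c)$, obtained by restricting $a$ if $j=i-1$ and by pushing $a$ up if $j=i$.
\end{description}

Labelings are written as tuples over $\Gamma$, from left to right. The dummy strings $\omega',\omega''$ ensure that every fiber of either question map has size $D_0:=2|\Omega|^2$, a power of two.

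If the formula is satisfiable, label the leaves by a fixed satisfying assignment and push the labels up the whole tree. Each answer then depends only on the level and on the coordinates kept in the corresponding question. So $\mathcal G_0$ is consistent.

For a strategy in $\mathcal G_0$, define the \emph{leakage} of prover $s\in\{1,2\}$ by
\[
\lambda_s:=\log D_0-H(u\mid v_s)\ \ge 0 .
\]

\begin{lemma}[Entropy inequality]\label{lem:entropy}
If the formula is unsatisfiable, then every strategy in $\mathcal G_0$ satisfies
\[
H(b_2)\ge\frac{\ell}{16}\big(1-h^5(\lambda_1+\lambda_2)\big).
\]
\end{lemma}

\begin{proof}
Let $P$ be the strategy. We may assume that $\lambda_1+\lambda_2\le h^{-5}$, and we show that $H(b_2)\ge\ell/16$.

Let $P_s$ be the law of $(u,b_s)$ under $P$. Let $Q_s$ be the law obtained by drawing $v_s$ from $P$ and then drawing $u$ uniformly from the fiber of the question. Then $\KL(P_s\|Q_s)=\lambda_s$, so Pinsker's inequality gives
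\begin{equation}\label{eq:pinsker}
\|P_1-Q_1\|_1+\|P_2-Q_2\|_1\le2\sqrt{2h^{-5}}\le\eps .
\end{equation}
The set $\Sigma_u$ depends only on the first question, so $Q_1$ is again a strategy.

Next we construct decoders, from the root downwards. Put
\[
\Lambda_h:=\{z\in\Gamma:\ P(b_2=z)\ge2^{-\ell/4}\},
\]
and $\Lambda_i:=\Lambda_h$ for $i>h$. For $i=h,\dots,1$, apply Lemma~\ref{lem:decode} to $\Lambda_i$ to obtain $\Pi_i$ and $\Dec_i$, and let $\Lambda_{i-1}$ be the set of labels that occur in the pairs of $\Pi_i$. The lemma applies at every step, because
\[
|\Lambda_i|\le2^{\ell/4}(2/\eps)^{h-i}<\eps2^{\ell/2}.
\]
Labels can now be \emph{pushed down}. A label $z$ at a level $i\le h$ gives the children the labels $\Dec_i(y_i,z)$, and a label at a higher level is copied. Pushing down from level $j$ to the leaves uses only the keys $y_i$ with $i\le j$.

Call a labeling of $V_j(c)$ \emph{bad} if all its labels lie in $\Lambda_j$ and pushing it down gives leaf labels that violate $c$. Let $\Bad$ be the event that $0<j<2h$ and $b_2$ is bad. This event is determined by $(u,b_2)$, and hence also by $(u,b_1)$.

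\begin{claim}\label{clm:chain}
For each type $e$, we have $P(\Bad,\text{ type }e)\le4\eps$ and $P(\text{type }e)\ge\frac1{4h}-\eps$.
\end{claim}

\begin{proof}
We compare consecutive types in the list $(1,0),(1,1),(2,1),(2,2),\dots,(2h,2h)$.

Let $0<j<2h$. Under $Q_2$, given a view with this $j$, the index $i$ is uniform in $\{j,j+1\}$ and independent of $\omega$. Therefore
\begin{equation}\label{eq:step2}
Q_2\big(\Bad,\text{ type }(j+1,j)\big)=Q_2\big(\Bad,\text{ type }(j,j)\big).
\end{equation}

Now let $1\le i<2h$, and let $p_i$ be the probability of this value of $i$ under $Q_1$. We show that
\begin{equation}\label{eq:step1}
Q_1\big(\Bad,\text{ type }(i,i)\big)\le Q_1\big(\Bad,\text{ type }(i,i-1)\big)+3\eps p_i .
\end{equation}
Condition on a view of the first prover with this $i$. Under $Q_1$, the index $j$ is then uniform in $\{i-1,i\}$ and independent of $\omega$. If $i>h$, the two values of $j$ give the same answer and the same notion of badness, so there is nothing to prove.

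If $i\le h$, the key $y_i$ is uniform, and the view determines whether the restriction $a^-$ of $a$ to $V_{i-1}(c)$ is bad. If it is, then $i>1$, because responses with $i=1$ satisfy $c$. In that case $\Bad$ holds whenever $j=i-1$, which is enough.

So suppose that $a^-$ is not bad, and let $a^+$ be the result of pushing $a$ up. The response $a$ consists of at most three sibling pairs. If one of them is outside $\Pi_i$, then its hash lies in $\Lambda_i$ with probability less than $2\eps$, and $a^+$ is bad with probability less than $2\eps$. Otherwise all labels of $a^-$ lie in $\Lambda_{i-1}$, so pushing $a^-$ down satisfies $c$. With probability at least $1-3\eps$, the map $\Dec_i$ recovers all the pairs. Pushing $a^+$ down then passes through $a^-$, and $a^+$ is not bad. This proves \eqref{eq:step1}.

Replacing $Q_s$ by $P_s$ in \eqref{eq:step2} or \eqref{eq:step1} costs at most the sum of $|P_s-Q_s|$ over the outcomes of the two types involved. For each $s$ these pairs of types are disjoint. By \eqref{eq:pinsker}, the total cost along the list is at most $\eps$. The event $\Bad$ never occurs in the first or the last type, and $\sum_ip_i\le1$, so the first assertion follows by telescoping.

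Similarly, any two consecutive types are equally likely under the appropriate $Q_s$. So the probabilities of the $4h$ types under $P$ differ by at most $\eps$, which gives the second assertion.
\end{proof}

Let $\Top$ be the event $h\le j<2h$, which consists of $2h$ types. By Claim~\ref{clm:chain},
\[
P(\Bad)\le16/h\qquad\text{and}\qquad P(\Top)\ge1/2-2/h .
\]
On $\Top$, the second view contains all the keys and a single label $b_2\in\Gamma$. Pushing this label down gives an assignment to all the variables, which is determined by the view. Under $Q_2$ the clause $c$ is uniform given the view, so the assignment violates it with probability at least $\gamma$. Hence
\[
\gamma\,Q_2(\Top,\ b_2\in\Lambda_h)\le Q_2(\Bad)\le16/h+\eps .
\]
By \eqref{eq:pinsker} again, $P(\Top,\ b_2\in\Lambda_h)=O(1/h)$. So for large $h$ we have $P(b_2\in\Gamma\setminus\Lambda_h)\ge1/4$. Each value in $\Gamma\setminus\Lambda_h$ has probability less than $2^{-\ell/4}$, and therefore $H(b_2)\ge\ell/16$.
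\end{proof}

The inequality of Lemma~\ref{lem:entropy} is linear, which allows it to be added over correlated copies of the game.

\begin{lemma}[Repetition]\label{lem:repeat}
Suppose that the formula is unsatisfiable. Let $(u^1,a^1),\dots,(u^t,a^t)$ be pairs of seeds and responses of $\mathcal G_0$, with any joint distribution. Write $\mathbf u$, $\mathbf v_s$ and $\mathbf b_s$ for the tuples of seeds, views and answers, and put $\lambda_s:=t\log D_0-H(\mathbf u\mid\mathbf v_s)$. Then
\[
H(\mathbf b_2)\ge\frac{\ell}{16}\big(t-h^5(\lambda_1+\lambda_2)\big).
\]
\end{lemma}

\begin{proof}
Let $Z_i$ consist of the seeds $u^{<i}$ and the second answers $b_2^{<i}$ of the first $i-1$ copies. Apply Lemma~\ref{lem:entropy} to the $i$-th copy conditioned on each value of $Z_i$, and average:
\[
H(b_2^i\mid Z_i)\ge\frac{\ell}{16}\Big(1-h^5\sum_{s=1,2}\big(\log D_0-H(u^i\mid v_s^i,Z_i)\big)\Big).
\]
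By the chain rule, the left sides sum to at most $H(\mathbf b_2)$.

For both values of $s$, the pair $(v_s^i,Z_i)$ is a function of $(\mathbf v_s,u^{<i})$. For $s=1$ this holds because the first answer is the whole response, which together with the seed determines the second answer. Consequently
\[
\sum_iH(u^i\mid v_s^i,Z_i)\ge\sum_iH(u^i\mid\mathbf v_s,u^{<i})=H(\mathbf u\mid\mathbf v_s),
\]
and the lemma follows by summing over $i$.
\end{proof}

\subsection{From Two Provers to Many}

\begin{proof}[Proof of Theorem~\ref{thm:game}]
Put $T:=h^6$, let $L$ be the largest power of two with $L\le\ell T/1000$, and put $r:=L^4$. Then $L=\Theta(h^8\log h)=O(\log^9n)$, and $L\ge64$ for large $h$.

Choose $r$ words in $\{1,2\}^T$, any two of which differ in at least $T/4$ positions. The greedy algorithm finds them in time $2^{O(T)}$, because a Hamming ball of radius $T/4$ has at most $2^{5T/6}$ points and $r\le2^{T/6}$.

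A seed of the final game is a tuple of $T$ seeds of $\mathcal G_0$, and a response is a tuple of responses to them. In each coordinate, prover $s$ plays the first or the second prover of $\mathcal G_0$, as prescribed by the $s$-th word. Its question and answer are the resulting tuples.

All fibers have size $D=D_0^T$. Responses and answers have $O(\ell T)=O(L)$ bits. Also
\[
\log|U|=O(Th\log q)=O(\ell T/h)\le L
\]
for large $h$. The game can be written down in time $2^{O(L)}$. If the formula is satisfiable, the game is consistent, because $\mathcal G_0$ is.

Now let the formula be unsatisfiable, and let $P$ be a strategy. We claim that any two distinct provers $s,s'$ are quiet together with probability less than $r^{-2}$. Suppose otherwise, and let $P'$ be $P$ conditioned on both being quiet. All entropies below refer to $P'$.

For each pair $(u,v)$ of a seed and a view of $s$ that occurs under $P'$,
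\[
P'(u,v)\le r^2P(u,v)\le r^2L^7P(v)/D=L^{15}P(v)/D .
\]
Relative entropy is nonnegative, so
\begin{equation}\label{eq:leak}
H(u\mid v_s)=\E_{P'}\log\frac{P'(v)}{P'(u,v)}\ge\log\frac{D}{L^{15}}+\E_{P'}\log\frac{P'(v)}{P(v)}\ge\log D-15\log L .
\end{equation}
The same bound holds for $s'$.

After possibly exchanging $s$ and $s'$, there are $t\ge T/8$ coordinates in which $s$ plays the first prover and $s'$ plays the second. Given the question of either prover, the seeds in the other coordinates have only $D_0^{T-t}$ possible values. So by \eqref{eq:leak}, the seeds in these $t$ coordinates have entropy at least $t\log D_0-15\log L$ given the view of that prover. This entropy does not decrease if we condition only on the part of the view in these coordinates. Lemma~\ref{lem:repeat} thus applies with $\lambda_1,\lambda_2\le15\log L$. Since $\log L=O(\log h)$, for large $h$ it gives
\[
H(v_{s'})\ge\frac{\ell}{16}\Big(\frac T8-30h^5\log L\Big)\ge\frac{\ell T}{200}\ge5L .
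\]
On the other hand, each view of $s'$ that occurs under $P'$ has probability at least $8^{-L}$ under $P$. There are at most $8^L$ such views, so $H(v_{s'})\le3L$. This contradiction proves the claim.

Finally, the number $X$ of quiet provers satisfies $X\le1+\binom X2$. Hence
\[
\E_P[X]\le1+\binom r2r^{-2}\le2,
\]
and the game is $L$-sound.
\end{proof}

\end{document}
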